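\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\PG{\mbox{\rm PG}}
\def\AG{\mbox{\rm AG}}
\def\tr{\mathop{\rm tr}\nolimits}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title{Generalized quadrangles with Property (G) and good eggs in even characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the generalized quadrangles of order $(q,q^2)$, $q$ even, that have Property (G) at a pair of points. They are the duals of the flock quadrangles and the quadrangles $T_3(O)$ with $O$ a Tits ovoid. We also prove that every good egg in even characteristic is regular, which answers a question of Hirschfeld and Thas. The proofs compare an ovoid of $W(q)$ with the quadrics that have the same polarity, and study this comparison on the Klein quadric.
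\end{abstract}

\medskip \noindent \textbf{Keywords}: generalized quadrangle, Property (G), egg, ovoid, Klein quadric\\
\textbf{MSC2020}: 51E12, 51E20, 51E21

\section{Introduction}

A {\em triad} of a generalized quadrangle is a set $T$ of three mutually noncollinear points. If the quadrangle has order $(q,q^2)$, $q>1$, then $|T^\perp|=q+1$, and $T$ is called {\em $3$-regular} if also $|T^{\perp\perp}|=q+1$. The quadrangle has {\em Property (G)} at a pair $\{x,y\}$ of distinct collinear points if every triad in $x^\perp$ that contains $y$ is $3$-regular. This property was introduced by Payne \cite{Pa}. It holds in the duals of the flock quadrangles and in the quadrangles $T_3(O)$, where $O$ is an ovoid of $\PG(3,q)$.

For odd $q$, Thas \cite{Th} proved that Property (G) at a flag characterizes the dual flock quadrangles, and Barwick, Brown and Penttila \cite{BBP} showed that one pair of points suffices. These proofs attach a family of ovoids of $\PG(3,q)$ to the quadrangle. For even $q$ they need the extra hypothesis that all these ovoids are elliptic quadrics; see also \cite{Br}. To our knowledge, the even case has remained open without this hypothesis. We settle it in Theorem \ref{mainG}: the only further examples are the quadrangles $T_3(O)$ with $O$ a Tits ovoid.

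For translation generalized quadrangles, Property (G) is closely related to the notion of a good egg \cite{TTV}. In odd characteristic there are good eggs that are not regular. Hirschfeld and Thas \cite[Open problem 11]{HT} ask whether all good eggs in even characteristic are regular. Regularity is known for eggs containing a pseudo-conic \cite{BL}, for eggs with two good elements \cite{RV}, and for good eggs all of whose pseudo-ovals through the good element are regular (see \cite[Section 8]{HT}). Theorem \ref{mainE} gives an affirmative answer in general. Eggs without a good element are not treated here.

Our method has a point in common with De Bruyn's construction \cite{DB} of hyperovals of the Klein quadric. He compares an arbitrary ovoid $O$ of $W(q)$ with an elliptic quadric that has the same polarity. The symmetric difference lifts to a hyperoval, whose plane sections come from ovals of $O$ together with their kernels. We evaluate certain power sums over $O$, which are the same as over such an elliptic quadric. Their values yield a family of quadrics with the given polarity, parametrized by the Klein quadric, which describes $O$ line by line. The ovals of $O$ then allow us to interpolate identities on the planes of the Klein quadric.

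Section \ref{sec2} collects auxiliary facts. In Section \ref{sec3} we prove the tool that replaces the hypothesis on the ovoids, namely a normal form for their affine equations. Its first step uses the matrix factorization of Blokhuis and Moorhouse \cite{BM}; power sums over ovoids were also used by Ball \cite{Ba}. Sections \ref{sec4} and \ref{sec5} contain the two main results.

We refer to \cite{PT,TTV} for background. An {\em egg} of $\PG(4n-1,r)$ is a set of $r^{2n}+1$ subspaces of dimension $n-1$, any three of which span a $(3n-1)$-space, such that each element lies in a $(3n-1)$-space, its {\em tangent space}, that is disjoint from the other elements. It is {\em good} at an element $E$ if every $(3n-1)$-space containing $E$ and two more elements contains exactly $r^n+1$ elements. It is {\em regular} if it arises from an ovoid of $\PG(3,r^n)$ by field reduction.

\section{Auxiliary properties of $W(q)$, $q$ even} \label{sec2}

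Let $q=2^h\geq 4$ and $W=\F_q^4$, with standard basis $e_0,\ldots,e_3$. Put $Q(x)=x_0x_3+x_1x_2$. The polar form $B$ of $Q$ defines the symplectic quadrangle $W(q)$. A line that is not totally isotropic is called {\em hyperbolic}. If $x$ is a vector or a matrix, possibly with polynomial entries, then $x^{(j)}$ is obtained by raising all entries to the power $2^j$. The quadratic forms with polar form $B$ are the forms $Q(x)+B(w,x^{(1)})$, $w\in W$.

Put $\pi_{ij}=x_iy_j+x_jy_i$. Then $B(x,y)=\pi_{03}+\pi_{12}$, and the Klein quadric is given by the form $\pi_{01}\pi_{23}+\pi_{02}\pi_{13}+\pi_{03}\pi_{12}$. We define
\[ x*y:=(\pi_{01},\pi_{02},\pi_{13},\pi_{23}),\qquad x^*:=\{x*y \mid y\in x^\perp\}. \]
The map $x\mapsto x^*$ is the well-known duality of $W(q)$. For a hyperbolic line $\ell$ we put $u_\ell:=x*y$, where $x,y$ is any basis of $\ell$ with $B(x,y)=1$.

\begin{lemma} \label{star}
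The following hold over $\F_q$ and over its algebraic closure.
\begin{enumerate}
\item[$(1)$] For every symplectic matrix $\varphi$ there are a symplectic matrix $\bar\varphi$ and a vector $c_\varphi$, with entries quadratic in those of $\varphi$, such that $\varphi x*\varphi y=\bar\varphi(x*y)+B(x,y)c_\varphi$.
\item[$(2)$] We have $u_\ell=u_{\ell^\perp}$. The product $*$ induces an isomorphism $\ell\otimes\ell^\perp\to W$, which identifies $\PP(\ell)\times\PP(\ell^\perp)$ with the quadric $Q(v)+B(u_\ell,v)^2=0$.
\item[$(3)$] The sets $x^*$, $x\neq0$, are totally isotropic lines and cover $W$. If $v\in x^*$, then $B(v*v',x^{(1)})=B(v,v')Q(x)$ for all $v'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $\bigwedge^2\varphi$ preserves the Klein form and $\pi_{03}+\pi_{12}$, and it fixes $e_0\wedge e_3+e_1\wedge e_2$. On the hyperplane $\pi_{03}=\pi_{12}$, this vector spans the kernel of $*$, and the polar form of the Klein form is the pull-back of $B$.

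(2) The first two claims are clear for $\ell=\langle e_0,e_3\rangle$, and follow in general from (1). Let $x\in\ell$ and $y\in\ell^\perp$, so that $\pi_{03}=\pi_{12}$. The Klein relation gives $Q(x*y)=\pi_{03}^2$. As $\langle x,y\rangle$ meets $\ell$, we also have $B(u_\ell,x*y)=\pi_{03}$.

(3) We have $e_0^*=\langle e_0,e_1\rangle$, so (1) applies. Every $v\neq 0$ is the image of the totally isotropic line with $\pi_{03}=\pi_{12}=\sqrt{Q(v)}$. Finally, for $v\in x^*$ the relations $x_i\pi_{jk}+x_j\pi_{ik}+x_k\pi_{ij}=0$ give
\begin{equation} \label{cl}
\begin{array}{ll}
Q(x)v_0=x_1^2v_1+x_0^2v_2, & Q(x)v_1=x_2^2v_0+x_0^2v_3,\\
Q(x)v_2=x_3^2v_0+x_1^2v_3, & Q(x)v_3=x_3^2v_1+x_2^2v_2.
\end{array}
\end{equation}
These are the coefficients of $v_3',v_2',v_1',v_0'$ in the last claim.
\end{proof}

Given $x\neq0$, choose $y_0$ with $B(x,y_0)=1$ and a basis $y_1,y_2$ of $\langle x,y_0\rangle^\perp$. The hyperbolic lines through $x$ are the lines $\ell=\langle x,y_0+sy_1+ty_2\rangle$ with $(s,t)\in\F_q^2$. They form the affine part of a plane of the Klein quadric, which we call the {\em plane of $x$}. On it, $u_\ell$ is an affine function of $(s,t)$ that runs through a coset of $x^*$.

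Let $O$ be an ovoid of $W(q)$, i.e.\ a set of $q^2+1$ mutually nonorthogonal points. A hyperbolic line that meets $O$ is called a {\em secant}.

\begin{lemma} \label{dens}
\begin{enumerate}
\item[$(1)$] If $\ell$ is hyperbolic, then exactly one of $\ell,\ell^\perp$ is a secant, and it contains two points of $O$.
\item[$(2)$] A polynomial of degree at most $q-2$ on the plane of $x$ that vanishes at all secants is zero.
\item[$(3)$] A polynomial of degree less than $q$ on $W$ that vanishes at all vectors $u_\ell$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A plane $y^\perp$ contains one point of $O$ if $y\in O$, and $q+1$ points otherwise. Counting in the planes through $\ell$ gives $|O\cap\ell|+|O\cap\ell^\perp|=2$. The two terms cannot both be positive.

(2) Let $P$ be the polynomial. It suffices to show that $P$ vanishes on $\F_q^2$, so suppose $x\notin O$. The $q+1$ points $z_i$ of the oval $O\cap x^\perp$ define affine functions $\lambda_i=B(z_i,y_0+sy_1+ty_2)$, and $\lambda_i$ vanishes at $\ell$ if and only if $z_i\in\ell^\perp$. Let $\ell_0$ be a nonsecant, with $\ell_0^\perp=\langle z_a,z_b\rangle$. By (1), $P\prod_{i\neq a,b}\lambda_i$ vanishes at all lines other than $\ell_0$. Its degree is less than $2(q-1)$, so its sum over $\F_q^2$ is zero. Hence $P(\ell_0)=0$.

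(3) The polynomial vanishes identically on a coset of each $x^*$. Its leading form therefore vanishes on each $x^*$, and so on $W$.
\end{proof}

We will also apply (2) and (3) to squares and fourth powers of such polynomials.

\section{Quadrics associated with an ovoid of $W(q)$} \label{sec3}

\subsection{Construction and basic properties}

For a form $\phi$ of degree divisible by $q-1$, put $\int\phi:=\sum_{x\in O}\phi(x)$. This depends only on $\phi$ as a function on $W$. Let $\tr$ be the linear functional on the quadratic forms in $X_0,\ldots,X_3$ with $\tr(X_iX_j)=B(e_i,e_j)$. It vanishes on $Q$ and on squares. If $B_x:=B(x,\cdot)$ and $L$ is a linear form, then $\tr(LB_x)=L(x)$.

\begin{lemma} \label{mom}
For all quadratic forms $\omega_0,\ldots,\omega_{h-1}$, we have $\int\prod_j\omega_j^{2^j}=\prod_j\tr(\omega_j)^{2^j}$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the $(q^2+1)\times 4^h$ matrix with entries $\prod_{j=0}^{h-1}x_{i_j}^{2^j}$, where $x\in O$ and $(i_j)\in\{0,1,2,3\}^h$. Let $G$ be the $h$-th Kronecker power of the Gram matrix of $B$. Then $\Phi G\Phi^T=(B(x,y)^{q-1})_{x,y\in O}$ has zeros on the diagonal and ones elsewhere. It is thus an idempotent of rank $q^2=4^h$, and $\Phi$ has full column rank. Cancelling $\Phi$ and $\Phi^T$ gives $G\Phi^T\Phi G=G$, so $\Phi^T\Phi=G^{-1}=G$. This is the claim for monomials $\omega_j$, and the general case follows by expansion.
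\end{proof}

In particular, these sums have the same value for $O$ as for an elliptic quadric with the same polarity. For a linear form $L$ we put
\[ \Lambda(L;\omega_2,\ldots,\omega_{h-1}):=\int Q\,X_0X_3\,L^2\prod_{j=2}^{h-1}\omega_j^{2^j}. \]

\begin{lemma} \label{rule}
\begin{enumerate}
\item[$(1)$] Replacing $X_0X_3$ by a quadratic form $\omega_0$ multiplies this sum by $\tr(\omega_0)$.
\item[$(2)$] If $x\in O$ and $M_2,\ldots,M_{h-1}$ are linear forms, then
\[ Q(x)\prod_{j=2}^{h-1}M_j(x)^{2^j}=\Lambda(B_x;M_2B_x,\ldots,M_{h-1}B_x). \]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The kernel of $\tr$ is spanned by the squares, $Q$, $X_0X_1$, $X_0X_2$, $X_1X_3$ and $X_2X_3$. For each of these, $Q\omega_0$ is a sum of terms $\omega'L'^2$ with $\tr(\omega')=0$. For instance, $Q^2=X_0^2X_3^2+X_1^2X_2^2$ and $QX_0X_1=(X_1X_3)X_0^2+(X_0X_2)X_1^2$. So the sum vanishes by Lemma \ref{mom}.

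(2) Choose a linear form $L$ with $L(x)\neq0$, and put $\phi=QL\prod_jM_j^{2^j}$. As a function, $\phi=Q\prod_j(M_j^2)^{2^{j-1}}(L^2)^{2^{h-1}}$, so $\int\phi=0$. Hence $\phi(x)=\int\phi B_x^{q-1}$. By (1) with $\omega_0=LB_x$, this equals $L(x)$ times the right-hand side.
\end{proof}

\begin{lemma} \label{alt}
We have $\Lambda=0$ whenever some $\omega_j$ is a square or equals $Q$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. We may assume that the other $\omega_i$ are products of two linear forms.

Suppose $\omega_j=M^2$ with $M\neq0$. If $j=h-1$, choose a linear form $M'$ with $\tr(MM')=1$ and take $\omega_0=MM'$. The summand then equals $Q(LM)^2\prod_{i=2}^{h-2}\omega_i^{2^i}(M'^2)^{2^{h-1}}$ as a function, so the sum is zero. If $j<h-1$, then $\omega_j^{2^j}\omega_{j+1}^{2^{j+1}}=(M\omega_{j+1})^{2^{j+1}}$. Every cubic form is a sum of terms $M'\omega'$ with $\omega'$ a square or $Q$; for instance, $X_0X_1X_3=X_1Q+X_2X_1^2$. So $\Lambda$ is a sum of values with $\omega_j=M'^2$ and $\omega_{j+1}=\omega'$, and these vanish by induction.

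Suppose $\omega_j=Q$. Call the $2^i$-th power of a linear form a factor of {\em level} $i$, with $i$ taken modulo $h$. Raise Lemma \ref{rule}(2) to the power $2^j$. It says that on $O$, the product of $Q^{2^j}$ with one factor of each level $i\neq j,j+1$ is a sum of products with one factor of each level $i\neq j$. Apply this to the summand, taking the factors from $X_0X_3$, $L^2$ and the $\omega_i^{2^i}$. In each resulting term, write the new factor of level $j+1$ as $(M^2)^{2^j}$. By Lemma \ref{rule}(1), each term contributes a multiple of a value of $\Lambda$ with $\omega_j$ a square, which is zero.
\end{proof}

Call a polynomial {\em $[a,b]$-affine} if it is a linear combination of products $\prod_{j=a}^b\xi_j^{2^j}$, where each $\xi_j$ has degree at most one.

\begin{proposition} \label{wmap}
There is a map $w:W\to W$ with $[2,h-1]$-affine components such that, for every hyperbolic line $\ell$, the quadratic form
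\[ I_\ell(x):=Q(x)+B(w(u_\ell),x^{(1)}) \]
vanishes on $O\cap\ell$.
\end{proposition}
\begin{proof}
Let $B(x,y)=1$. Modulo squares and $Q$, the form $B_xB_y$ is an affine function of $x*y$. By Lemma \ref{alt}, we can thus write $\Lambda(B_z;B_xB_y,\ldots,B_xB_y)=B(w(x*y),z^{(1)})$ with $w$ of the required shape. Now use Lemma \ref{rule}(2) with all $M_j=B_y$.
\end{proof}

If $e_3\in O$, then $O\setminus\{e_3\}$ consists of the points $(1,s,t,f(s,t))$ for some function $f$. For $\ell=\langle e_3,(1,s,t,0)\rangle$ we have $u_\ell=(0,0,s,t)$, and $I_\ell(e_3)=0$. Hence
\begin{equation} \label{geq}
g:=f+st=B\big(w(0,0,s,t),(1,s^2,t^2,0)\big).
\end{equation}

\subsection{The case where $w$ is not constant}

Suppose $w$ is not constant. Let $k\in\{2,\ldots,h-1\}$ be minimal such that its components are $[2,k]$-affine. Then
\[ B(w(u),z)=B(D(u),z)+B(u^{(k)},A(u)z), \]
where $D$ is a vector and $A$ is a nonzero matrix with $[2,k-1]$-affine entries. These entries are fourth powers of degree at most $2^k-4$. We write $w_\ell$, $A_\ell$, and so on for the values at $u_\ell$.

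We are free to replace $O$ by $\varphi O$ with $\varphi$ symplectic. Indeed, $w'(\bar\varphi u+c_\varphi)=\varphi^{(1)}w(u)+c$, with a suitable constant $c$, defines a map as in Proposition \ref{wmap} for $\varphi O$. It has the same $k$, and $A$ is replaced by $\bar\varphi^{(k)}A(\varphi^{(1)})^{-1}$.

We define
\begin{eqnarray*}
R(z) &:=& Q(Az)+B(u^{(k)},Az)^2+Q(z)+B(w,z)^2\\
&=& Q(Az)+Q(z)+B(D,z)^2.
\end{eqnarray*}
For $\ell=\langle x,y\rangle$ with $B(x,y)=1$, we put
\[ \epsilon_\ell:=B(A_\ell x^{(1)},A_\ell y^{(1)}),\qquad n_\ell:=A_\ell x^{(1)}*A_\ell y^{(1)}. \]

\begin{lemma} \label{sec}
\begin{enumerate}
\item[$(1)$] If the polynomial $I_\ell(x)$ on the plane of $x$ has degree less than $2^k$, then $A_\ell x^{(1)}\in(x^{(k)})^*$ for all $\ell$ in this plane. This applies to every $x\in O$.
\item[$(2)$] If $\ell$ is a secant and $x\in\ell$, then
\begin{eqnarray}
R_\ell(x^{(1)}) &=& (1+\epsilon_\ell)I_\ell(x)^2, \label{id1}\\
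\epsilon_\ell B(w_\ell,x^{(1)})^{2^k} &=& B(n_\ell,x^{(k+1)}). \label{id2}
\end{eqnarray}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $I_\ell(x)=P_0+s^{2^k}P_1+t^{2^k}P_2$, where all $P_i$ have degree less than $2^k$, and $P_i=B((x*y_i)^{(k)},A_\ell x^{(1)})$ for $i=1,2$. The hypothesis forces $P_1=P_2=0$. The claim follows, as $(x^{(k)})^*$ is a totally isotropic line. If $x\in O$, then $I_\ell(x)$ has degree less than $q$ and vanishes on $\F_q^2$, so it is zero.

(2) Both sides of (\ref{id1}) are quadratic forms in $x^{(1)}\in\ell^{(1)}$, with the same polar form. They vanish at the two points of $O\cap\ell$, by (1) and Lemma \ref{star}(2). Both sides of (\ref{id2}) are linear in $x^{(k+1)}$. They agree at these two points, by (1) and Lemma \ref{star}(3).
\end{proof}

Suppose $e_3\in O$. By Lemma \ref{sec}(1), at $u=(0,0,s,t)$ we can write
\[ A(1,s^2,t^2,0)^T=(a,b,c,d)^T,\qquad Ae_3=(0,0,c',d')^T. \]
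Apply Lemma \ref{sec}(1) and (\ref{cl}) to the point $(1,s,t,f)$. We find that, as functions on $\F_q^2$,
\begin{equation} \label{aff}
g^{2^k}a=s^{2^{k+1}}b+c+f^2c',\qquad g^{2^k}b=t^{2^{k+1}}a+d+f^2d'.
\end{equation}

\begin{lemma} \label{edge}
Suppose $k=h-1$. Then $B(A_\ell x^{(1)},A_\ell y^{(1)})=0$ for every hyperbolic line $\ell$, every $x\in\ell$ and every $y\in\ell^\perp$.
\end{lemma}
\begin{proof}
The claim is symmetric in $\ell$ and $\ell^\perp$, so we may assume that $\ell$ is a secant. By additivity we may assume $x\in O$, and then $x=e_3$.

By (\ref{geq}), $g$ is the square of a polynomial $\gamma=\mu+s\nu+t\rho$, where $\mu,\nu,\rho$ are $[1,h-2]$-affine. So are $a,b,c,d$. As $g^{2^k}=\gamma$ on $\F_q^2$, the equations (\ref{aff}) read
\[ \gamma a+sb+c+s^2t^2c'=g^2c',\qquad \gamma b+ta+d+s^2t^2d'=g^2d'. \]
The left-hand sides have degree less than $q$. The right-hand sides are fourth powers of degree less than $5q/2$. In reducing one of their monomials modulo $s^q-s$ and $t^q-t$, we lower an exponent by $q-1$ at most twice. So every monomial $s^it^j$ on the left satisfies $(i\bmod4)+(j\bmod 4)\leq2$.

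Let $\partial_1,\partial_2$ be the derivatives of $\F_q[s^2,t^2]$ with respect to $s^2$ and $t^2$. Note that $\partial_1\partial_2$ annihilates $\mu,a,b,c,d$. The terms that are even in $s$ and odd in $t$ give $\partial_i(\rho a)=\partial_i(\rho b+a)=0$. The terms that are even in both variables give
\[ c'=\partial_1\mu\,\partial_2a+\partial_2\mu\,\partial_1a,\qquad d'=\partial_1\mu\,\partial_2b+\partial_2\mu\,\partial_1b. \]
Put $J=\partial_1a\,\partial_2b+\partial_2a\,\partial_1b$. The first relations imply $(a+b\rho)\partial_ia=a\rho\,\partial_ib$, so $a\rho J=0$. If $a\rho=0$, they imply $\partial_ia=0$. In either case $J=0$. For $i=1,2$ we now have $B(Ae_3,Ae_i)=d'\partial_ia+c'\partial_ib=J\,\partial_i\mu=0$, which proves the claim.
\end{proof}

\begin{lemma} \label{one}
For every hyperbolic line $\ell$, we have $\epsilon_\ell=1$, and $R_\ell$ vanishes on $\ell^{(1)}$.
\end{lemma}
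\begin{proof}
Consider the plane of a point $x$. On it, $\epsilon$ is a square of degree at most $2^{k+1}-6$, while $R(x^{(1)})$ and $I(x)$ are fourth powers of degree less than $2^{k+1}$. If $k\leq h-2$, the difference of the two sides of (\ref{id1}) is the square of a polynomial of degree less than $3q/4$. If $k=h-1$, Lemma \ref{edge} lets us represent $\epsilon$ by the fourth power $B(Ax^{(1)},Ay_0^{(1)})$. The difference is then the fourth power of a polynomial of degree less than $3q/4$. By Lemma \ref{dens}(2), (\ref{id1}) is in both cases a polynomial identity on the plane of $x$.

Suppose $\epsilon_\ell\neq1$. For every $x\in\ell$, this identity shows that $I(x)$ has degree less than $2^k$ on the plane of $x$. By Lemma \ref{sec}(1), $B((x*y)^{(k)},A_\ell x^{(1)})=0$ for all $x\in\ell$ and $y\in\ell^\perp$. The exponents $0,2,2^k,2^k+2$ are distinct and less than $q$, so $B((x*y)^{(k)},A_\ell x'^{(1)})=0$ for all $x,x'\in\ell$ and $y\in\ell^\perp$. By Lemma \ref{star}(2), $A_\ell$ vanishes on $\ell^{(1)}$. In particular, $\epsilon_\ell=0$.

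So on the plane of $x$, the polynomial $\sqrt\epsilon$ has degree less than $q/2$ and takes only the values $0$ and $1$. It is therefore constant. Any two points are joined by a path of hyperbolic lines, so $\epsilon$ is constant. If $\epsilon=0$, then $A_\ell$ vanishes on $\ell^{(1)}$ and on $(\ell^\perp)^{(1)}$ for all $\ell$. This contradicts Lemma \ref{dens}(3). Hence $\epsilon=1$, and (\ref{id1}) gives the second claim.
\end{proof}

\begin{lemma} \label{glob}
Over the algebraic closure of $\F_q$, we have $R=0$, all matrices $A(u)$ are symplectic, and $w_\ell=n_\ell^{(h-k)}$ for every hyperbolic line $\ell$.
\end{lemma}
\begin{proof}
On the plane of a point $x$ of $\PG(3,q)$, we have the polynomial identity
\[ 1=B(Ax^{(1)},Ay_0^{(1)})+s^2B(Ax^{(1)},Ay_1^{(1)})+t^2B(Ax^{(1)},Ay_2^{(1)}). \]
The three coefficients are fourth powers, so the last two vanish. Together with $\epsilon_\ell=\epsilon_{\ell^\perp}=1$, this shows that $A_\ell$ is symplectic. So $R_\ell$ has zero polar form. It vanishes on $\ell^{(1)}$ and on $(\ell^\perp)^{(1)}$, hence $R_\ell=0$. By Lemma \ref{dens}(3), $R=0$ identically in $u$. Its polar form then shows that $A(u)$ is always symplectic.

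By Lemma \ref{star}(1), $n_\ell=n(u_\ell)$ for a polynomial map $n$ whose components are squares of degree less than $2^{k+1}$. So the components of $w+n^{(h-k)}$ are fourth powers of polynomials of degree less than $q/2$. By (\ref{id2}), $B(w_\ell+n_\ell^{(h-k)},x^{(1)})=0$ if $\ell$ is a secant and $x\in\ell$. By Lemma \ref{dens}(2), this holds for all hyperbolic lines of $\PG(3,q)$. Using both $\ell$ and $\ell^\perp$, and then Lemma \ref{dens}(3), we obtain $w=n^{(h-k)}$.
\end{proof}

\begin{proposition} \label{chern}
We have $h=2k-1$, and $A$ and $D$ are constant.
\end{proposition}
\begin{proof}
Let $\mathcal H$ be the variety of hyperbolic lines over the algebraic closure, and let $\mathcal L$ be its tautological bundle of rank $2$. Then $\mathcal H$ is the Klein quadric minus a smooth hyperplane section $Y$. The codimension two Chow group of the Klein quadric is freely generated by the classes $\alpha,\beta$ of the two kinds of planes. The divisor class group of $Y$ is generated by a hyperplane section, which has class $\alpha+\beta$. By the localization sequence \cite[Proposition 1.8]{Fu}, $\mathrm{Pic}(\mathcal H)=0$ and the codimension two Chow group of $\mathcal H$ is $\mathbb Z$. The class $c_2(\mathcal L)$ is represented by the lines in a plane, so it is a generator. As $\mathcal L\oplus\mathcal L^\perp$ is trivial, $c_2(\mathcal L^\perp)=-c_2(\mathcal L)$. By the splitting principle, the Frobenius pull-back $\mathcal L^{(j)}$ satisfies $c_2(\mathcal L^{(j)})=4^jc_2(\mathcal L)$.

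Put $l=h-k+1$ and $\mathcal M=A^{(h-k)}\mathcal L^{(l)}$. Then $\mathcal M\cong\mathcal L^{(l)}$. By Lemma \ref{glob}, the fibre of $\mathcal M$ at $\ell$ is a hyperbolic line $m$ with $u_m=w_\ell$. By Lemma \ref{star}(2), the identity $R=0$ says that $A$ induces an isomorphism
\[ \PP(\mathcal M)\times_{\mathcal H}\PP(\mathcal M^\perp)\longrightarrow\PP(\mathcal L^{(k)})\times_{\mathcal H}\PP(\mathcal L^{(k)\perp}). \]
As $\mathcal H$ is connected, this isomorphism preserves the two rulings everywhere or interchanges them everywhere. So $\PP(\mathcal M)$ is isomorphic over $\mathcal H$ to one of the two factors on the right. Since $\mathrm{Pic}(\mathcal H)=0$, we get $\mathcal M\cong\mathcal L^{(k)}$ or $\mathcal M\cong\mathcal L^{(k)\perp}$. Hence $4^l=\pm4^k$, and $l=k$.

Now $w=n^{(h-k)}$ is a polynomial in $u^{(k)}$ of degree less than $2^{k+1}$ in $u$. So $A$ and $D$ are constant.
\end{proof}

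\subsection{A normal form}

For $p=(s,t)$ and $p'=(s',t')$, put $[p,p']=st'+ts'$. We call $f:\F_q^2\to\F_q$ an {\em ovoid function} if $f(0)=0$ and $f(p)+f(p')+[p,p']\neq0$ whenever $p\neq p'$. The points $(1,p,f(p))$ then form an ovoid of $W(q)$ together with $e_3$.

If $h=2k-1\geq3$, we put $\sigma=2^k$, $\theta=2^{k-1}$ and
\[ F(S,T):=ST+S^{\sigma+2}+T^\sigma. \]
This polynomial defines the Tits ovoid \cite{Ti}. Modulo $q-1$ we have $\sigma^2=2$ and $\sigma\theta=1$, and $\sigma\pm2$ are units. Hence, as functions,
\begin{eqnarray}
F(\mu S,\mu^{\sigma+1}T) &=& \mu^{\sigma+2}F(S,T), \label{scale}\\
F(S+S_0,T+T_0) &=& F(S,T+S_0^\sigma S)+T_0S+S_0T+F(S_0,T_0). \label{shift}
\end{eqnarray}

\begin{proposition} \label{nf}
An ovoid function is either a form $st+\alpha s^2+\beta t^2$, or $h\geq3$ is odd and it equals $F(S,T)$ for two independent linear forms $S,T$.
\end{proposition}
\begin{proof}
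If $w$ is constant, use (\ref{geq}). Otherwise $A$ is a constant symplectic matrix and $h=2k-1$. After a substitution of determinant $1$ in $(s,t)$, we may assume $(c',d')=(0,1)$. Then $\epsilon=1$ gives $a=1$. Write $b=b_0+b_1s^2+b_2t^2$. By (\ref{geq}) and (\ref{aff}),
\[ g=g_0+t^\sigma+s^\sigma b\qquad\mbox{and}\qquad g=s^2b^\theta+c^\theta, \]
where $g_0$ is affine in $s^2,t^2$, and $b^\theta,c^\theta$ are affine in $s^\sigma,t^\sigma$. Comparing coefficients gives $b_2=0$, $b_1=b_1^\theta$ and $g_0=b_0^\theta s^2$. As $A$ is invertible, $b_1\neq0$, so $b_1=1$. Hence $f=F(s,t+b_0^\theta s)$.
\end{proof}

\section{Generalized quadrangles of order $(q,q^2)$, $q$ even, with Property (G)} \label{sec4}

\subsection{Description by functions}

Let $\mathcal S$ be a generalized quadrangle of order $(q,q^2)$, $q\geq4$ even, with Property (G) at $\{x,y\}$. Put $L=xy$. We use the following result of Payne and Thas \cite{PT2}; see also \cite{Th,BBP}.

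\begin{proposition}
The set $x^\perp\setminus L$ has the structure of an affine space $\AG(3,q)$. The lines of $\mathcal S$ through $x$, other than $L$, form a parallel class. The planes containing no line of this class are the sets $\{x,z\}^\perp\setminus\{y\}$ with $z\in y^\perp\setminus L$.
\end{proposition}

So $q=2^h$. We identify the affine space with $\F_q^2\times\F_q$, in such a way that the lines through $x$ are vertical. Let $Z$ be the set of points not collinear with $x$. It is the union of $q$ {\em classes} $Z_u=u^\perp\setminus L$, $u\in L\setminus\{x\}$, each of size $q^3$. For $z\in Z$, the affine points collinear with $z$ form the graph of a function $f_z$ on $\F_q^2$. The class $Z_y$ gives the affine functions.

Let $N(z,z')$ be the number of zeros of $f_z+f_{z'}$. Every triad has $q+1$ centres, so for $z\neq z'$ the values of $N(z,z')$ are as follows.
\[ \begin{array}{l|cc}
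 & \mbox{collinear} & \mbox{noncollinear}\\ \hline
\mbox{same class} & 0 & q\\
\mbox{different classes} & 1 & q+1
\end{array} \]
In particular, the set $\mathcal F=\{f_z\mid z\in Z\}$ determines $\mathcal S$. A line of $\mathcal S$ that misses $L$ is called a {\em rosette}. It contains one affine point and one point of each class.

\begin{lemma} \label{col}
\begin{enumerate}
\item[$(1)$] If $\kappa:Z\to\F_q$ is injective on every rosette, then the fibres of $\kappa$ are the classes.
\item[$(2)$] For $u\neq u'$, the bipartite collinearity graph between $Z_u$ and $Z_{u'}$ is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A fibre $C$ meets every rosette once. So every affine point is collinear with $q^2$ points of $C$, and $|C|=q^3$. For $z\in C$ this gives $\sum_{z'\in C}N(z,z')=q^4$. The term $z'=z$ equals $q^2$, at most $q-1$ terms are $0$, and no term is $1$. As $q^2+(q^3-q)q=q^4$, all remaining terms equal $q$. So $C$ is the class of $z$.

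(2) If $z,z''\in Z_u$ are noncollinear, then the triad $\{z,z'',u'\}$ has $q$ centres in $Z_{u'}$. Two collinear points of $Z_u$ are both noncollinear with some third point of $Z_u$. Finally, every point of $Z_{u'}$ has a neighbour in $Z_u$.
\end{proof}

\begin{lemma} \label{shape}
Let $z\in Z\setminus Z_y$. Up to an affine function, $f_z$ is an anisotropic quadratic form, or equals $F(S,T)$ with $S,T$ independent linear forms.
\end{lemma}
\begin{proof}
Add to the graph of $f_z$ the point at infinity of the vertical lines. By the table, the resulting set of $q^2+1$ points meets every plane in $1$ or $q+1$ points. If a line contains $j\geq2$ of them, then $q^2+1=j+(q+1)(q+1-j)$, so $j=2$. The set is thus an ovoid of $\PG(3,q)$, and the plane at infinity is tangent to it. By a theorem of Segre \cite[Chapter 16]{Hi}, some symplectic polarity maps each of its points to its tangent plane. Writing out the alternating form, we find $\lambda\neq0$ and a linear form $m$ such that
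\[ f_z(p)+f_z(p')+\lambda[p,p']+m(p+p')\neq0\quad\mbox{whenever } p\neq p'. \]
So $(f_z+m+f_z(0))/\lambda$ is an ovoid function. Now apply Proposition \ref{nf} and (\ref{scale}).
\end{proof}

Given $p_0$, write $f_z(p_0+p)$ as the sum of an affine function of $p$ and a function as in Lemma \ref{shape}; this is possible by (\ref{shift}). We call these the {\em affine part} and the {\em principal part} of $f_z$ at $p_0$. For $z\in Z_y$ the principal part is $0$.

For $z\notin Z_y$, the principal part vanishes only at $p=0$. By the table, the point of $Z_y$ that belongs to the affine part is then collinear with $z$ and with $(p_0,f_z(p_0))$. So it lies on the rosette joining these two points. We conclude:
\begin{quote}
$(*)$ On a rosette whose affine point lies over $p_0$, all functions have the same affine part at $p_0$, and any two of their principal parts agree only at $0$.
\end{quote}

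\subsection{The case where all functions are quadratic}

This case is due to Thas \cite{Th} and to Barwick, Brown and Penttila \cite{BBP}. Lemma \ref{col} gives a short argument.

\begin{lemma} \label{flock}
If all principal parts are quadratic forms, then $\mathcal S$ is the dual of a flock quadrangle.
\end{lemma}
\begin{proof}
The principal part $\delta_z$ of $f_z$ does not depend on $p_0$. By $(*)$, for each $p\neq0$ the map $z\mapsto\delta_z(p)$ is injective on rosettes. By Lemma \ref{col}(1), $\delta_z=\delta_u$ is constant on each class $Z_u$. So $Z_u$ gives all $q^3$ functions $\delta_u+\mbox{affine}$. The $q$ forms $\delta_u$ have anisotropic differences, i.e.\ they form a $q$-clan. The sets $\{(p,f(p),\nabla f(p))\mid p\in\F_q^2\}$, $f\in\mathcal F$, are precisely the cosets of the subgroups that define the flock quadrangle of this $q$-clan (see \cite{TTV}). So $\mathcal F$ is the set of functions of the dual of that quadrangle.
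\end{proof}

\subsection{The general case}

\begin{lemma} \label{tan}
Let $f=F(S,T)$, and let $f'$ be an anisotropic quadratic form or a function $F(S',T')$, where $S,T$ and $S',T'$ are independent. Suppose $f+f'$ vanishes only at $0$. Then $f'=F(\xi S,\eta T)$ with $\xi\neq1$, $\eta\neq1$ and $\xi\eta\neq1$.
\end{lemma}
\begin{proof}
If $\alpha$ and $\beta$ are both nonzero or both zero, then $\alpha\tau^2+\beta\tau^\sigma$ and $\alpha\tau^2+\beta\tau^{\sigma+2}$ have nonzero roots in $\F_q$. Restricting to the line $S=0$ therefore shows that $f'$ is not a quadratic form.

Let $p\neq0$ satisfy $S(p)=S'(p)$, and put $\delta=T(p)+T'(p)$. Then $(f+f')(\tau p)=S(p)\delta\tau^2+\delta^\sigma\tau^\sigma$, so $S(p)=0$. Such $p$ exist, so $S'=\xi S$ with $\xi\neq1$.

Let $p\neq0$ satisfy $T(p)=T'(p)$. Then
\[ (f+f')(\tau p)=(1+\xi)S(p)T(p)\tau^2+(1+\xi^{\sigma+2})S(p)^{\sigma+2}\tau^{\sigma+2}, \]
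so $T(p)=0$. Hence $T'=\eta T$ with $\eta\neq1$.

If $\xi\eta=1$, then $f+f'=(1+\xi^{\sigma+2})S^{\sigma+2}+(1+\eta^\sigma)T^\sigma$, which has a nonzero root.
\end{proof}

\begin{theorem} \label{mainG}
Let $\mathcal S$ be a generalized quadrangle of order $(q,q^2)$, $q$ even, that has Property (G) at a pair of collinear points. Then $\mathcal S$ is the dual of a flock quadrangle, or $\mathcal S\cong T_3(O)$ with $O$ a Tits ovoid.
\end{theorem}
\begin{proof}
The quadrangle of order $(2,4)$ is unique and is a dual flock quadrangle \cite{PT}. So let $q\geq4$. By Lemma \ref{flock}, we may assume that some principal part has the form $F(S,T)$. We choose coordinates such that $S$ is proportional to $s$. Below, $u$ and $u'$ range over $L\setminus\{x,y\}$.

\medskip\noindent\textbf{Step 1:} {\em Every $z\in Z_u$ has}
\[ f_z=F\big(\xi_us,\,\eta_u(t+\zeta_zs)\big)+m_zt+m_z's+c_z, \]
{\em and $\lambda_u:=\xi_u\eta_u$ runs once through $\F_q^*$.}

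By (\ref{shift}), the form $S$ does not depend on $p_0$. By $(*)$, Lemma \ref{tan} and Lemma \ref{col}(2), every $f_z$ with $z\notin Z_y$ has the displayed shape, with nonzero constants $\xi_z,\eta_z$. Put $\xi_z=\eta_z=0$ on $Z_y$. By Lemma \ref{tan}, the functions $\xi$, $\eta$ and $\xi\eta$ are injective on rosettes. Now apply Lemma \ref{col}(1).

\medskip\noindent\textbf{Step 2:} {\em Put $\rho_u=\xi_u^{\sigma+1}/\eta_u$. After adding a multiple of $s$ to $t$, there are constants $r,r'$ such that $\zeta_z=rm_z^\sigma$ and $\rho_u=r\lambda_u^\sigma+r'$ for all $z$ and $u$. Exactly one of $r,r'$ is zero.}

By (\ref{shift}), moving the origin to $p_0=(s_0,t_0)$ replaces $\zeta_z$ by $\zeta_z+\rho_us_0^\sigma$, and $m_z$ by $m_z+\lambda_us_0$. Let $z\in Z_u$ and $z'\in Z_{u'}$, $u\neq u'$, lie on a rosette over $p_0$. By $(*)$ and Lemma \ref{tan},
\[ \zeta_z+\zeta_{z'}=(\rho_u+\rho_{u'})s_0^\sigma,\qquad m_z+m_{z'}=(\lambda_u+\lambda_{u'})s_0. \]
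Put $r_{uu'}=(\rho_u+\rho_{u'})/(\lambda_u+\lambda_{u'})^\sigma$. By Lemma \ref{col}(2), $\zeta_z+r_{uu'}m_z^\sigma$ is constant on $Z_u\cup Z_{u'}$. Fixing $z'$ and varying $p_0$ shows that $m_z$ is not constant on $Z_u$. So $r_{uu'}$ does not depend on $u'$, and by symmetry it is a constant $r$. Hence $\zeta_z+rm_z^\sigma$ and $\rho_u+r\lambda_u^\sigma$ are constants, and the coordinate change makes the first one zero. The last claim holds because $\rho_u\neq0$ for all $u$, while $\lambda_u$ takes every nonzero value.

\medskip\noindent\textbf{Step 3:} {\em After rescaling $s$ or $t$, the nonaffine members of $\mathcal F$ are either all functions of type} (a) {\em or all functions of type} (b){\em , where $\tau\in\F_q^*$, $a\in\F_q^2$ and $c\in\F_q$:}
\[ \mbox{(a)}\quad \tau F(p)+[p,a]+c,\qquad\qquad\mbox{(b)}\quad \tau F\big((p+a)/\tau\big)+c. \]

By Step 2, a point $z\in Z_u$ is determined by $(m_z,m_z',c_z)$. So all $q^3$ triples occur. If $r=0$, we rescale $t$ such that $r'=1$. Then $\eta_u=\xi_u^{\sigma+1}$, and (\ref{scale}) gives (a). If $r'=0$, we rescale $s$ such that $r=1$. Then $\xi_u=\eta_u^{\sigma+1}$, and $F(\xi_us,\eta_ut)=\tau F(p/\tau)$ with $\tau=1/\lambda_u$. Translating this function over $a=(s_0,t_0)$ gives $\zeta=\lambda_u^\sigma s_0^\sigma=m^\sigma$. So its $q^3$ translates of type (b) are the functions of $Z_u$.

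\medskip\noindent\textbf{Step 4:} {\em In both cases, $\mathcal S\cong T_3(O)$.}

Give $\AG(4,q)$ coordinates $(\tau,a,c)$. Let $O$ be the Tits ovoid at infinity that consists of $(0,0,1)$ and the points $(1,p,F(p))$. The points of $T_3(O)$ are the affine points, the affine hyperplanes that meet infinity in a tangent plane of $O$, and a symbol $(\infty)$. Let $\Pi$ be the hyperplane $\tau=0$.

First take $(x,y)=((\infty),\Pi)$. The points of $x^\perp\setminus L$ are the hyperplanes $\tau F(p)+[p,a]+c=c_0$. Labelling them by $(p,c_0)$, we obtain the affine functions and the functions (a). Next take $(x,y)=(\Pi,(\infty))$. The points of $x^\perp\setminus L$ are the points $(0,p,c_0)$ of $\Pi$, and we obtain the affine functions and the functions (b). As $\mathcal F$ determines $\mathcal S$, the theorem follows.
\end{proof}

\section{Good eggs of $\PG(4n-1,r)$, $r$ even} \label{sec5}

Let $\mathcal E$ be an egg of $\PG(4n-1,r)$, $r$ even, that is good at $E_\infty$. Put $q=r^n=2^h$. In this section we use vector space dimensions. The underlying space is $V$, and $T_i$ is the tangent space at $E_i$. Two known facts are needed.
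\begin{itemize}
\item A spread of $n$-spaces of a $3n$-space is Desarguesian if it induces a spread in the span of any two of its elements \cite{BC}.
\item For even $r$, the tangent spaces of a pseudo-oval ($q+1$ subspaces of dimension $n$ in a $3n$-space, any three of which span it) contain a common $n$-space, its nucleus; see \cite[Section 6]{HT}.
\end{itemize}

\begin{lemma} \label{model}
There are $\F_r$-linear coordinates $V=\F_q\times\F_q^2\times\F_q$ such that $E_\infty=\{(0,0,c)\mid c\in\F_q\}$ and the other elements are
\[ E_p=\{(\tau,\tau p,M_p(\tau))\mid\tau\in\F_q\},\qquad p\in\F_q^2. \]
Here the maps $M_p$ are additive, $M_0=0$, and $\tau\mapsto M_p(\tau)+M_{p'}(\tau)+[p,p']\tau$ is bijective whenever $p\neq p'$.
\end{lemma}
\begin{proof}
In $V/E_\infty$, the images of the other $q^2$ elements partition the complement of $\bar T=T_\infty/E_\infty$. The span of two images contains exactly $q$ images and meets $\bar T$ in an $n$-space. So these spans are the lines of an affine plane of order $q$. Two parallel lines meet only inside $\bar T$, and therefore have the same trace on $\bar T$. Two intersecting lines meet in just one image, and therefore have disjoint traces. The traces thus complete the images to a spread as in the first fact.

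Use the tangent space at one element, which we call $E_0$, as a complement of $E_\infty$. We obtain coordinates in which $T_\infty$ is $\tau=0$, the $E_p$ are as stated, and
\[ T_p=\{(\tau,\tau p+v,M_p(\tau)+G_p(v))\mid\tau\in\F_q,\ v\in\F_q^2\}, \]
with $\F_r$-linear maps $M_p,G_p$ and $M_0=G_0=0$.

Let $v\neq0$. The $E_p$ with $p$ on an affine line with direction $v$ form a pseudo-oval together with $E_\infty$. For each such $p$, its nucleus lies in $T_\infty\cap T_p$, and so equals $\{(0,\mu v,G_p(\mu v))\mid\mu\in\F_q\}$. Hence $G_{p+\mu v}(v)=G_p(v)$ for all $\mu$. It follows that
\[ G_{(s,t)}(v_1,v_2)=\Gamma_1(t,v_1)+\Gamma_2(s,v_2) \]
for certain maps $\Gamma_1,\Gamma_2$. Also, $G_{\mu v}(v)=0$ gives $\Gamma_1(\mu v_2,v_1)=\Gamma_2(\mu v_1,v_2)$. Taking $v_2=1$ and then $v_1=1$, we find that $G_p(v)=\lambda([p,v])$, where $\lambda=\Gamma_1(1,\cdot)$ is $\F_r$-linear.

For $p\neq p'$, the condition $T_p\cap E_{p'}=0$ says that $\tau\mapsto M_p(\tau)+M_{p'}(\tau)+\lambda([p,p']\tau)$ is bijective. If a nonzero $\F_r$-linear functional $\chi$ vanished on the image of $\lambda$, then the $q^2$ functionals $\chi\circ M_p$ would be distinct. But $\F_q$ has only $q$ such functionals. So $\lambda$ is bijective, and we replace the last coordinate $c$ by $\lambda^{-1}(c)$.
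\end{proof}

\begin{theorem} \label{mainE}
Every good egg of $\PG(4n-1,r)$, $r$ even, is regular.
\end{theorem}
\begin{proof}
We may assume $n\geq2$, so $q\geq4$. Write $M_p(\tau)=\sum_{i=0}^{h-1}\phi_i(p)\tau^{2^i}$. It suffices to show that $\phi_i=0$ for $i\neq0$. Indeed, the elements of $\mathcal E$ are then $q^2+1$ points of $\PG(3,q)$, no three of which are collinear.

The bijectivity in Lemma \ref{model} is inherited by the adjoints of the $M_p$ with respect to the absolute trace form. So for each $\tau\neq0$, both
\[ f_\tau=\sum_i\phi_i\,\tau^{2^i-1}\qquad\mbox{and}\qquad f_\tau^*=\sum_i\phi_i^{2^{h-i}}\,\tau^{2^{h-i}-1} \]
are ovoid functions. The characters $\tau^{2^i-1}$, $0\leq i<h$, of $\F_q^*$ are distinct. Hence, for $i\neq0$, the functions $\phi_i$ and $\phi_i^{2^{h-i}}$ lie in the span of the functions $f_\tau+st$ and $f_\tau^*+st$.

Suppose first that all $f_\tau$ and $f_\tau^*$ are quadratic forms. Then $\phi_i$ and $\phi_i^{2^{h-i}}$ both lie in $\langle s^2,t^2\rangle$, which forces $\phi_i=0$.

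By Proposition \ref{nf}, we may now assume $h=2k-1\geq3$. For each monomial in the above span, the binary digits of the exponents occupy the positions $\{1\}$, $\{k\}$ or $\{1,k\}$. Raising to the power $2^{h-i}$ shifts these positions by $-i$ modulo $h$. As $h$ is odd, no nontrivial shift preserves $\{1,k\}$. So for $i\neq0$ the only possibly nonzero $\phi_i$ are $\phi_{k-1}=L_1^\sigma$ and $\phi_k=L_2^2$, with linear forms $L_1,L_2$. Thus
\[ f_\tau=\phi_0+\tau^{\theta-1}L_1^\sigma+\tau^{\sigma-1}L_2^2. \]

If $\phi_0$ had no terms of degree $\sigma+2$, then neither would any $f_\tau$ or $f_\tau^*$, and we would be in the first case. So $f_\tau=F(S,T_\tau)$, where $S\neq0$ does not depend on $\tau$. The terms of degree $\sigma$ give $T_\tau=T+\tau^{\theta(\theta-1)}L_1$ for a fixed linear form $T$. The terms of degree $2$ then show that
\[ \tau^{\theta(\theta-1)}SL_1+\tau^{\sigma-1}L_2^2 \]
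does not depend on $\tau$. The exponents $\theta(\theta-1)$ and $\sigma-1$ lie strictly between $0$ and $q-1$, and they have different parity. Hence $L_1=L_2=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} S. Ball. On ovoids of $O(5,q)$. {\em Adv. Geom.} 4 (2004), 1--7.
\bibitem{BC} A. Barlotti and J. Cofman. Finite Sperner spaces constructed from projective and affine spaces. {\em Abh. Math. Sem. Univ. Hamburg} 40 (1974), 231--241.
\bibitem{BBP} S. G. Barwick, M. R. Brown and T. Penttila. Flock generalized quadrangles and tetradic sets of elliptic quadrics of $\PG(3,q)$. {\em J. Combin. Theory Ser. A} 113 (2006), 273--290.
\bibitem{BM} A. Blokhuis and G. E. Moorhouse. Some $p$-ranks related to orthogonal spaces. {\em J. Algebraic Combin.} 4 (1995), 295--316.
\bibitem{Br} M. R. Brown. Projective ovoids and generalized quadrangles. {\em Adv. Geom.} 7 (2007), 65--81.
\bibitem{BL} M. R. Brown and M. Lavrauw. Eggs in $\PG(4n-1,q)$, $q$ even, containing a pseudo-conic. {\em Bull. London Math. Soc.} 36 (2004), 633--639.
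\bibitem{DB} B. De Bruyn. An infinite family of hyperovals of $Q^+(5,q)$, $q$ even. arXiv preprint, September 2023.
\bibitem{Fu} W. Fulton. {\em Intersection Theory}. Second edition, Springer, 1998.
\bibitem{Hi} J. W. P. Hirschfeld. {\em Finite Projective Spaces of Three Dimensions}. Oxford University Press, 1985.
\bibitem{HT} J. W. P. Hirschfeld and J. A. Thas. Arcs, caps and generalisations in a finite projective space. arXiv:2503.06243, 2025.
\bibitem{Pa} S. E. Payne. An essay on skew translation generalized quadrangles. {\em Geom. Dedicata} 32 (1989), 93--118.
\bibitem{PT2} S. E. Payne and J. A. Thas. Generalized quadrangles with symmetry, Part II. {\em Simon Stevin} 49 (1976), 81--103.
\bibitem{PT} S. E. Payne and J. A. Thas. {\em Finite Generalized Quadrangles}. Second edition, European Mathematical Society, 2009.
\bibitem{RV} S. Rottey and G. Van de Voorde. Characterisations of elementary pseudo-caps and good eggs. {\em Electron. J. Combin.} 22 (2015).
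\bibitem{Th} J. A. Thas. Generalized quadrangles of order $(s,s^2)$, III. {\em J. Combin. Theory Ser. A} 87 (1999), 247--272.
\bibitem{TTV} J. A. Thas, K. Thas and H. Van Maldeghem. {\em Translation Generalized Quadrangles}. World Scientific, 2006.
\bibitem{Ti} J. Tits. Ovo\"{\i}des et groupes de Suzuki. {\em Arch. Math.} 13 (1962), 187--198.
\end{thebibliography}

\end{document}
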